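\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{mathtools,amsthm,amssymb,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{prop}[theorem]{\sc Proposition}
\newtheorem{cor}[theorem]{\sc Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\HV}{\mathcal H}
\newcommand{\En}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\Max}{Max}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Strict convexity of the effective Hamiltonian in 1d]{Strict convexity of the effective Hamiltonian\\ in independent media in 1d}
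\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B27, 35F21, 60K35, 60K37.}
\keywords{Viscous Hamilton-Jacobi equation, stochastic homogenization, effective Hamiltonian, corrector, directed polymer, last-passage percolation, shape function}

\begin{abstract}
We prove that the effective Hamiltonian of the quadratic viscous Hamilton-Jacobi equation in a $1+1$ dimensional random checkerboard is strictly convex, and that the same holds for its lattice counterpart. Equivalently, the shape function of the planar directed polymer is differentiable for all i.i.d.\ weights with finite moments. So is the shape function of last-passage percolation, wherever it is below the largest possible weight. It follows that the lattice equation has a corrector for every slope.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the effective Hamiltonian $\HV$ of the viscous Hamilton-Jacobi (HJ) equation
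\begin{equation}\label{HJ}
\partial_tu+\tfrac12\partial^2_{xx}u+\tfrac12(\partial_xu)^2+V(t,x)=0,\qquad V(t,x):=\omega_{\lceil t\rceil}(\lfloor x\rfloor),\tag{HJ}
\end{equation}
and of its lattice counterpart
\begin{equation}\label{dHJ}
u(n-1,x)=w(x)+H_\beta\big(w(x+1)-w(x)\big),\qquad w:=u(n,\cdot)+\omega_n.\tag{dHJ}
\end{equation}
Both equations are solved backward in time, and the weights $\omega_n(x)$, $(n,x)\in\Z^2$, are independent and identically distributed. Here $H_\beta(p):=\beta^{-1}\log(1+e^{\beta p})$ for $0<\beta<\infty$, which is the viscous case, and $H_\infty(p):=\max\{p,0\}$.

For time-independent media in one dimension, Davini \cite{D} and Kosygina and Yilmaz \cite{KY} proved homogenization of nondegenerate viscous HJ equations and identified the obstruction to the existence of correctors: the slopes without a corrector form intervals on which $\HV$ is flat. When the medium is independent in time as well as in space, this obstruction is expected to disappear. The conjecture is that $\HV$ is affine on no interval, and that every slope has a corrector.

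We prove the first statement for \eqref{HJ} and both for \eqref{dHJ}; see Section \ref{sec:result} for the precise results. The solutions of \eqref{dHJ} are the free energies of the nearest-neighbor directed polymer and, for $\beta=\infty$, the passage times of the corner growth model. An affine piece of $\HV$ is a corner of their shape function. Our main result is thus a proof of the long-standing differentiability conjecture for these models, for general weights with finite moments. At zero temperature we have to leave out the endpoints of the percolation cone, which can only be present if the weights have an atom at their maximum.

The proof needs neither exact solvability nor a continuous symmetry of the medium. It rests on two observations. Inserting one layer into the medium, and shifting the later layers by one site, has an effect on the mean free energy that is known exactly. On the other hand, in an affine piece of $\HV$ the optimal paths are so straight that they have no distant competitors, and this makes the effect of the insertion local. Many insertions can then be performed at once, which changes the direction of the path at a smaller cost than a corner allows.

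\subsection{Literature review.}
Convex viscous HJ equations in time-dependent ergodic media were homogenized in \cite{KV,JST}. Correctors need not exist in stationary ergodic media \cite{LS}, and their existence is tied to extremality properties of $\HV$, see \cite{CS}. Ergodicity alone gives no regularity of limit shapes, as was shown for first-passage percolation in \cite{HM}.

For forcing with rapidly decaying correlations, Bakhtin and Khanin \cite{BK} conjectured that there is a unique stationary solution for each slope. For the Burgers equation with shear invariant forcing, $\HV$ is exactly quadratic, and such solutions were constructed in \cite{BCK,BL}. For non-quadratic Hamiltonians, they were obtained in \cite{DDGLR} for an unspecified unbounded set of slopes. On the lattice, correctors are known as Busemann functions. Their existence was proved in \cite{GRS,JR} under differentiability hypotheses on the shape function. The same possible gaps appear in the problem of fixed points of queues \cite{MP}.

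As far as we know, differentiability of the lattice shape function was previously available only for solvable weights, see for instance \cite{Ro,Se}, and in the percolation cone; for its edge, see \cite{AD}. The closest work to ours is that of Bakhtin and Dow \cite{BD1,BD2}, see also \cite{BE}. They prove differentiability for models in continuous space by applying an infinitesimal shear that preserves the law of the underlying noise. The idea of comparing directions through a law-preserving deformation of the medium is theirs. A lattice or a checkerboard has no infinitesimal shears, and the main difficulty here is to control a deformation of size one.

Several other ideas below have precedents. Computing a free energy by adding one unit to the system is the cavity method, see \cite{ASS}. Lemma \ref{lem:influence} combines the link between weights and replica overlaps \cite{CH} with the principle that straight paths force large fluctuations \cite{WA,NP}. The modification of weights in Proposition \ref{prop:zero} is in the tradition of \cite{LN}. The appendix contains simple versions of estimates from \cite{Al,M02}.

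\subsection{Outline of the paper.}
Section \ref{sec:prelim} contains the statements and the plan of the proof. In Section \ref{sec:straight} we show that an affine piece of $\HV$ forces the paths to be straight, and in Section \ref{sec:meeting} that competing paths must then meet often. Section \ref{sec:insertion} studies the insertion of one layer. The lattice results are proved in Section \ref{sec:proof}, and equation \eqref{HJ} is treated in Section \ref{sec:continuum}. Three standard estimates are proved in the appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{Assumptions and statement of the main results}\label{sec:result}
We write $\P$, $\E$ for the law of the weights and the corresponding expectation, $\omega_\circ$ for a single weight, and we call $\omega_n$ the $n$-th \emph{layer}. We assume:
\begin{itemize}
\item[(A1)] the weights are i.i.d.\ and not almost surely constant;
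\item[(A2)] $\E|\omega_\circ|^q<\infty$ for every $q<\infty$.
\end{itemize}
A \emph{path} is a finite sequence of integers $(\pi_m,\dots,\pi_n)$ with steps in $\{0,1\}$. For a finite family of numbers, set $\Max_\beta a_i:=\beta^{-1}\log\sum_ie^{\beta a_i}$ and $\Max_\infty a_i:=\max_ia_i$. The point-to-point and point-to-line free energies are
\[
G(m,x;n,y):=\underset{\pi_m=x,\ \pi_n=y}{\Max_\beta}\ \sum_{i=m+1}^n\omega_i(\pi_i),\qquad
F^\theta_T:=\underset{\pi_0=0}{\Max_\beta}\ \En(\pi),\qquad \En(\pi):=\sum_{n=1}^T\omega_n(\pi_n)+\theta\pi_T.
\]
Thus $F_T^\theta=u(0,0)$, where $u$ solves \eqref{dHJ} with $u(T,x)=\theta x$. It is known, see \cite{M04,RS}, that the limits
\[
\HV(\theta):=\lim_{T\to\infty}\frac{F^\theta_T}{T},\qquad g(v):=\lim_{T\to\infty}\frac{G(0,0;T,\lfloor vT\rfloor)}{T}
\]
exist almost surely and in $L^1$ and are deterministic. The \emph{shape function} $g$ is concave and continuous on $[0,1]$, it satisfies $g\ge g(0)=g(1)=\E\omega_\circ$, and
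\begin{equation}\label{duality}
\HV(\theta)=\max_{v\in[0,1]}\big(g(v)+\theta v\big).
\end{equation}

\begin{theorem}\label{thm:lattice}
Assume (A1)-(A2).
\begin{itemize}
\item[\em (i)] If $\beta<\infty$, then $g\in C^1(0,1)$ and $\HV$ is strictly convex on $\R$.
\item[\em (ii)] If $\beta=\infty$, then $g$ is differentiable at every $v\in(0,1)$ such that $g(v)<\esssup\omega_\circ$. If $\omega_\circ$ is unbounded above, or has no atom at its essential supremum, then $g\in C^1(0,1)$ and $\HV$ is strictly convex on $\R$.
\end{itemize}
\end{theorem}

\begin{cor}\label{cor:correctors}
Assume (A1)-(A2). If $\beta=\infty$, assume also that $\omega_\circ$ is bounded below and has no atom at its essential supremum. Then, for every $v\in(0,1)$, the limit
\[
U^v(n,x):=\lim_{T\to\infty}\big(G(n,x;T,\lfloor vT\rfloor)-G(0,0;T,\lfloor vT\rfloor)\big)
\]
exists almost surely. For every $\theta\in\R$, equation \eqref{dHJ} has a corrector with slope $\theta$, that is, a solution $U$ on $\Z^2$ with stationary increments and $\E\,U(n,x)=\theta x-n\HV(\theta)$.
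\end{cor}

Equation \eqref{HJ} is understood through the Hopf-Cole transformation. Its effective Hamiltonian is
\begin{equation}\label{contH}
\HV(\theta):=\lim_{T\to\infty}\frac1T\log\mathsf W\Big[\exp\Big(\int_0^TV(t,X_t)\,dt+\theta X_T\Big)\Big],
\end{equation}
where $\mathsf W$ is the expectation over a Brownian motion $X$ started at $0$.

\begin{theorem}\label{thm:pde}
Assume (A1) and that the weights are bounded. Then the effective Hamiltonian of \eqref{HJ} is strictly convex on $\R$.
\end{theorem}

\begin{remark}
The set where $g=\esssup\omega_\circ$ is an interval, so only its endpoints are not covered by Theorem \ref{thm:lattice}-(ii). We do not prove strict concavity of $g$, which is the dual conjecture. Nor do we treat non-quadratic Hamiltonians in the continuum.
\end{remark}

\subsection{Description of the proof strategy}\label{sec:strategy}
We argue by contradiction. Suppose that $g$ has a corner at some $v\in(0,1)$, with $g(v)<\esssup\omega_\circ$ if $\beta=\infty$. By \eqref{duality}, there are $\theta\in\R$ and $\delta>0$ such that
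\begin{equation}\label{flat}
\HV(\theta')=g(v)+\theta'v\qquad\hbox{for $|\theta'-\theta|\le\delta$.}\tag{F}
\end{equation}
This hypothesis is in force in Sections \ref{sec:straight}--\ref{sec:insertion}. We set $\lambda:=\HV(\theta)$, $F:=F^\theta_T$ and $a_T:=\E F^\theta_T$.

Let $\Delta$ be the change of $F$ when a layer is inserted at time $t$. Its mean is $a_{T+1}-a_T$, which is $\lambda$ on average over $T$. Let $\Delta^R$ be the change obtained when the path may only be readjusted within distance $R$ of $t$. Local changes at distant times add up. Since each insertion adds a step $1$ to the path, \eqref{flat} forces the mean of $\Delta^R$ to be asymptotically at most $\lambda-\delta(1-v)$, for every $R$. The core of the proof is to show that $\Delta^R$ nevertheless approximates $\Delta$ as $R\to\infty$.

We use the following notation. For $\beta<\infty$, $Q$ is the Gibbs measure $Q(\pi):=e^{\beta(\En(\pi)-F)}$ on paths of length $T$ from the origin. For $\beta=\infty$, $Q$ is the unit mass at the first maximizer of $\En$ in lexicographic order. Averages under $Q$ are denoted by $\av\cdot$, and $X$ is a sample from $Q$. The \emph{deficit} of a path $\pi$ is $F-\En(\pi)$. Two paths \emph{meet} at time $n$ if they have the same position at that time.

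The symbols $\bP$, $\bE$ refer to the joint law of the weights, of the sampled paths and of an independent time $t$, uniform in $\{1,\dots,T\}$. Tightness always refers to $T\to\infty$. An event depending on $R$ is \emph{negligible} if its probability satisfies $\lim_{R\to\infty}\limsup_{T\to\infty}\bP=0$. Constants may depend on $\beta,\theta,\delta,v$ and the law of $\omega_\circ$, but never on $T$ or $R$.

Finally, we fix $w_1<w_2$ with $\P(\omega_\circ\le w_1)>0$ and $p:=\P(\omega_\circ\ge w_2)>0$. If $\beta=\infty$ we also require $w_1>g(v)$. A site is \emph{low} if its weight is at most $w_1$.

\section{Straightness of the paths}\label{sec:straight}

Let $\X_\ell(n,x)$ be the largest deviation from its mean of a point-to-point or point-to-line free energy (with slope $\theta$) that starts at $(n,x)$ and has at most $\ell$ steps. By Lemma \ref{lem:conc}, it exceeds $\ell^{5/9}$ only with superpolynomially small probability. By the same lemma, $\E G(0,0;n,y)+\theta'y\le n\HV(\theta')$ for all $\theta'$. Taking $\theta'=\theta\pm\delta$ and using \eqref{flat}, we get
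\begin{equation}\label{corner}
G(n,x;n+m,x+y)+\theta y\le m\lambda-\delta|y-vm|+\X_\ell(n,x)\qquad\hbox{for $m\le\ell$.}
\end{equation}

\begin{lemma}\label{lem:tube}
For every $q$, $\bP(\max_n|X_n-vn|\ge T^{4/7})\le C_qT^{-q}$. If $\beta=\infty$ and $M$ is fixed, then with probability tending to $1$ all paths with deficit at most $M$ satisfy $\max_n|\pi_n-vn|<T^{4/7}$.
\end{lemma}

\begin{proof}
With probability at least $1-C_qT^{-q}$, we have $\X_T(n,x)\le T^{5/9}$ for all $0\le x\le n\le T$. In that case $F\ge T\lambda-CT^{5/9}$ by Lemma \ref{lem:conc}. By \eqref{corner}, the free energy of the paths through $(n,x)$ is at most $T\lambda-\delta|x-vn|+2T^{5/9}$. Both claims follow, because $5/9<4/7$.
\end{proof}

Let $2\le s\le T^{4/7}$ and $\ell:=\lfloor s^{7/4}\rfloor$. Set $n_0:=0$, and let $n_{i+1}$ be the first $n>n_i$ such that
\[
|X_n-X_{n_i}-v(n-n_i)|\ge s,\qquad\hbox{or}\qquad n=n_i+\ell,\qquad\hbox{or}\qquad n=T.
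\]
We stop at $n_k=T$ and call $\Sigma:=(n_i,X_{n_i})_{i\le k}$ the \emph{skeleton} of $X$ at scale $s$. Each piece is determined by its length and its displacement, so that
\begin{equation}\label{kraft}
\sum_\Sigma(\ell+1)^{-2k(\Sigma)}\le1.
\end{equation}

\begin{prop}\label{prop:skeleton}
There is $s_0$ such that $\bE k\le3T/\ell$ whenever $s_0\le s\le T^{4/7}$.
\end{prop}

\begin{proof}
Let $k'$ be the number of pieces that end with a deviation of at least $s$. Then $k\le k'+2T/\ell$. The free energy of the paths with skeleton $\Sigma$ is at most
\[
\Gamma(\Sigma):=\sum_{i<k}G(n_i,X_{n_i};n_{i+1},X_{n_{i+1}})+\theta X_T .
\]
For $\beta<\infty$ this gives $F\le\Gamma(\Sigma)-\beta^{-1}\log Q(\Sigma)$. By \eqref{kraft}, the entropy of $\Sigma$ under $Q$ is at most $2\av k\log(\ell+1)$. Hence $F\le\av\Gamma+C\av k\log\ell$, and this is clear for $\beta=\infty$ too. By \eqref{corner},
\[
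\Gamma(\Sigma)\le T\lambda-\delta sk'+k\ell^{5/9}+\sum_{n<T}\big(\X_\ell\one_{\{\X_\ell>\ell^{5/9}\}}\big)(n,X_n).
\]
The last sum has mean at most $CT/\ell$, by Lemmas \ref{lem:conc} and \ref{lem:animal}. Moreover $T\lambda-a_T\le CT^{5/9}\le C\ell^{5/9}T/\ell$. Therefore
\[
\delta s\,\bE k'\le C\ell^{5/9}\big(\bE k'+T/\ell\big).
\]
Since $\ell^{5/9}\le s^{35/36}$, we conclude that $\bE k'\le T/\ell$ for $s$ large.
\end{proof}

If no skeleton time lies strictly between $t$ and $t\pm m$, these two times belong to the same piece. Hence, for $s_0\le s\le T^{4/7}$ and $m\ge1$,
\begin{equation}\label{window}
\bP\big(t\pm m\notin[0,T]\ \hbox{ or }\ |X_{t\pm m}-X_t\mp vm|>3s\big)\le Cms^{-7/4}.
\end{equation}
Let $r$ be the number of consecutive steps $0$ that $X$ makes right after time $t$. Use \eqref{window} with $s=vm/4$, or Lemma \ref{lem:tube} when this value exceeds $T^{4/7}$, recalling that $r\le T$. We obtain
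\begin{equation}\label{runs}
\bP(r\ge m)\le Cm^{-3/4}\qquad\hbox{for all $m\ge1$.}
\end{equation}

We say that a path $Y$ is \emph{$(j,K,M)$-regular} at a time $n\in[K,T-K]$ if:
\begin{itemize}
\item[(a)] it makes at least $j$ steps of each kind in each of the windows $(n-K,n]$ and $(n,n+K]$;
\item[(b)] $|\omega_m(x)|\le M$ whenever $|m-n|\le K$ and $|x-Y_n|\le K$;
\item[(c)] when $\beta=\infty$, it visits at least $j$ low sites in each of the two windows.
\end{itemize}

\begin{lemma}\label{lem:regular}
For every $j$ and $\eps>0$ there are $K$ and $M$ such that, for each fixed $m\in\Z$,
\[
\limsup_{T\to\infty}\bP\big(X\hbox{ is not $(j,K,M)$-regular at }t+m\big)\le\eps .
\]
\end{lemma}

\begin{proof}
Since $t$ is uniform, we may take $m=0$. By \eqref{window} with $s=K^{2/3}$, the displacement in each window is $vK+O(K^{2/3})$, except with probability $CK^{-1/6}$. This gives (a) for $K$ large.

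By Lemma \ref{lem:animal}, except with probability $C/K$, the weights visited in a window are bounded by $\sqrt K$, and $\X_K\le K^{5/9}$ at its starting point. By \eqref{corner}, the sum of these weights is then at most $Kg(v)+CK^{2/3}$. With fewer than $j$ low sites it would be at least $Kw_1-j(|w_1|+\sqrt K)$. Since $w_1>g(v)$ when $\beta=\infty$, this gives (c) for $K$ large.

Once $K$ is fixed, the largest $|\omega_m(x)|$ in (b) has bounded mean, again by Lemma \ref{lem:animal}. This determines $M$.
\end{proof}

Regularity will be used through the following \emph{rearrangement}. Suppose that two paths are $(s,K,M)$-regular at time $n$, and that their distance at that time is positive and at most $s$. Reorder their steps in $(n,n+K]$, so that the left path makes its steps $1$ first and the right path makes its steps $0$ first. The new paths meet in $(n,n+K]$, they agree with the old ones outside $(n,n+K)$, and each energy changes by at most $2KM$. The same can be done backward in time. If the paths already meet at time $n$, no rearrangement is needed.

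\section{Competing paths meet}\label{sec:meeting}

We first show that sites far from $X$ have little influence on it. Fix a scale $s$ as in Proposition \ref{prop:skeleton}. For $n_i<n\le n_{i+1}$ set $c_n:=X_{n_i}+v(n-n_i)$, so that $|X_n-c_n|\le s+1$. For a site $z=(n,x)$ with $1\le n\le T$, let
\[
\psi_z(X):=\one\{2s\le|x-c_n|\le10s\}.
\]
This is a function of the skeleton. It vanishes if $X$ visits $z$, and it equals $1$ if $3s+1\le|x-X_n|\le9s-1$.

The average $\av{\psi_z}$ is a nonincreasing function of the weight $w$ at $z$. For $\beta<\infty$, this is because
\begin{equation}\label{cavity}
\av{\psi_z}=\frac{Z_\psi}{Z_0+Z_1e^{\beta w}},\qquad Q(X_n=x)=\frac{Z_1e^{\beta w}}{Z_0+Z_1e^{\beta w}},
\end{equation}
with $Z_\psi,Z_0,Z_1\ge0$ independent of $w$. For $\beta=\infty$, raising $w$ either leaves $X$ unchanged or replaces it by a path through $z$. Let $\av\cdot^*$ be the average after $w$ has been replaced by an independent copy $w^*$, and define
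\[
I_s(z):=\E\big[\big(\av{\psi_z}-\av{\psi_z}^*\big)\one\{w\le w_1,\ w^*\ge w_2\}\big].
\]

\begin{lemma}\label{lem:influence}
For $s_0\le s\le T^{4/7}$, we have $\sum_zI_s(z)\le CTs^{-1/3}$.
\end{lemma}

\begin{proof}
Let $\phi_z:=p-\one\{w\ge w_2\}$, which is bounded and centered. By symmetry in $(w,w^*)$ and by monotonicity,
\[
\E\big[\phi_z\av{\psi_z}\big]=\E\big[\big(\av{\psi_z}-\av{\psi_z}^*\big)\one\{w<w_2\le w^*\}\big]\ge I_s(z).
\]
Hence $\sum_zI_s(z)\le\bE S_\Sigma$, where $S_\Sigma:=\sum_z\phi_z\psi_z$. For a fixed skeleton, $S_\Sigma$ is a sum of at most $CsT$ independent, bounded, centered variables. Lemma \ref{lem:entropy}, \eqref{kraft} and Proposition \ref{prop:skeleton} give
\[
\bE S_\Sigma\le C\sqrt{sT\,\bE k\,\log\ell}\le CTs^{-3/8}\sqrt{\log s}.\qedhere
\]
\end{proof}

For a second path $Y$ and a fixed $m\in\Z$, consider the statement:
\begin{equation}\label{meet}
\begin{gathered}
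\hbox{it is negligible that $X$ and $Y$ do not meet in $[t+m-R,t+m]$,}\\
\hbox{and it is negligible that they do not meet in $[t+m,t+m+R]$.}
\end{gathered}\tag{M}
\end{equation}

\begin{prop}\label{prop:positive}
Let $\beta<\infty$, and let $X,Y$ be independent samples from $Q$. Then \eqref{meet} holds for every $m$.
\end{prop}

\begin{proof}
We may take $m=0$.

\emph{Step 1: $|X_t-Y_t|$ is tight.} By \eqref{cavity}, the decrease of $\av{\psi_z}$ between $w=w_1$ and $w=w_2$ is at least $cZ_\psi Z_1/(Z_0+Z_1)^2$. For $|w|\le M$, the product $\av{\psi_z}Q(X_n=x)$ is at most $C_MZ_\psi Z_1/(Z_0+Z_1)^2$. Thus
\[
\E\big[\av{\psi_z}\,Q(X_n=x)\,\one\{|w|\le M\}\big]\le C_MI_s(z).
\]
Summing over $z$, Lemma \ref{lem:influence} gives
\[
\bP\big(4s<|X_t-Y_t|\le8s,\ |\omega_t(Y_t)|\le M\big)\le C_Ms^{-1/3}.
\]
We sum over dyadic $s\le T^{4/7}$ above a large threshold. Larger distances are excluded by Lemma \ref{lem:tube}, and $\omega_t(Y_t)$ is tight by Lemma \ref{lem:regular}. The claim follows.

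\emph{Step 2.} Fix $s,K,M$. Let $\mathcal C_n$ be the event that $X$ and $Y$ are $(s,K,M)$-regular at $n$, that $|X_n-Y_n|\le s$, and that they do not meet in $[n-R,n]$. Let $\mathcal D_n$ be the event that they meet in $(n,n+K]$ but not in $[n-R,n]$. The rearrangement maps $\mathcal C_n$ into $\mathcal D_n$ and is at most $4^K$-to-one. Hence $\bP(\mathcal C_n)\le4^Ke^{4\beta KM}\bP(\mathcal D_n)$.

The events $\mathcal D_n$ and $\mathcal D_{n'}$ are disjoint when $K\le n'-n\le R$. So at most $K(T/R+1)$ of them occur, and $\mathcal C_t$ is negligible. Together with Step 1 and Lemma \ref{lem:regular}, this proves the first half of \eqref{meet}. For the second half, reverse time in Step 2.
\end{proof}

\begin{prop}\label{prop:zero}
Let $\beta=\infty$. Let $Y$ be a random path, possibly depending on $t$ and on additional randomness. Assume that its deficit is tight and that it satisfies the conclusion of Lemma \ref{lem:regular}. Then \eqref{meet} holds for every $m$.
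\end{prop}

\begin{proof}
Set $b:=w_2-w_1$.

\emph{Step 1: $|X_{t+m}-Y_{t+m}|$ is tight, with bounds on its tails, as $T\to\infty$, that do not depend on $m$.} Fix $M$, an integer $J>M/b$ and $K$, and let $s\ge\max\{s_0,2K\}$. Let $A=\{z_1,\dots,z_J\}$ be a set of sites with times in $(n,n+K]$. Denote by $\mathcal F_{n,A}$ the event that the sites of $A$ are low and are all visited by some path $\pi$ with deficit at most $M$ and $4s<|X_n-\pi_n|\le8s$. On this event, $\psi_z(X)=1$ for all $z\in A$.

Resample the weights at $z_1,\dots,z_J$, one after the other. With conditional probability $p^J$ they all become at least $w_2$, and then $\pi$ has more energy than $X$. So there is a first index $i$ at which the selected maximizer changes. At that stage $\psi_{z_i}$ drops from $1$ to $0$, while the weight at $z_i$ goes from at most $w_1$ to at least $w_2$. Each intermediate medium has law $\P$, so
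\[
p^J\,\P(\mathcal F_{n,A})\le\sum_{z\in A}I_s(z).
\]
Only sets $A$ that lie on a path matter, so each site occurs in at most $C_K$ pairs $(n,A)$. By Lemma \ref{lem:influence}, $\sum_{n,A}\P(\mathcal F_{n,A})\le C_KTs^{-1/3}$. Now sum over dyadic $s$ as before, and use Lemma \ref{lem:tube} and the two assumptions on $Y$.

\emph{Step 2.} Fix $s,K,M$. Set $M':=(8K+1)M$, and fix an integer $J>4M'/b$ and $K'>2K$. Let $\mathcal C_n$ be the event that there is a path $\pi$ with deficit at most $M$ such that:
\begin{itemize}
\item $X$ and $\pi$ do not meet in $[n-R,n]$;
\item at both times $n$ and $n+K'$, they are $(s,K,M)$-regular and within distance $s$;
\item $X$ visits at least $J$ low sites in $(n+K,n+K'-K]$.
\end{itemize}
We claim that $\mathcal C_t$ is negligible. Let $\mathcal C_{n,A}$ be the part of $\mathcal C_n$ where the first $J$ of these low sites form the set $A$.

On $\mathcal C_{n,A}$, rearrange $X$ and $\pi$ forward from $n$ and backward from $n+K'$. The resulting paths $\tilde X,\tilde\pi$ meet in $[n,n+K]$ and in $[n+K'-K,n+K']$, and their deficits add up to at most $M'$. Exchanging their portions between two such meetings preserves this sum. We thus find two paths with deficit at most $M'$ that both visit all of $A$ and do not meet in $[n-R,n]$: namely $\tilde X$, and $\tilde\pi$ with its middle portion replaced by that of $\tilde X$.

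Resample the weights in $A$, and suppose that they all become at least $w_2$. Let $D$ be the total increase. The new maximum of the energy lies in $[F+D-M',F+D]$. So our two paths still have deficit at most $M'$. Moreover, any path with new deficit at most $M'$ collects at least $D-2M'$ of the increase, and hence visits more than half of the sites of $A$. The new medium therefore belongs to the event
\[
\mathcal D_n:=\left\{\begin{array}{c}\hbox{any two paths with deficit at most $M'$ meet in $(n,n+K']$,}\\ \hbox{but some two of them do not meet in $[n-R,n]$}\end{array}\right\},
\]
and its selected maximizer visits $A$. Thus $p^J\P(\mathcal C_{n,A})\le\P(\mathcal D_n,\ X\hbox{ visits }A)$. A given path visits at most $C_{K'}$ of the relevant sets $A$, so $\P(\mathcal C_n)\le Cp^{-J}\P(\mathcal D_n)$. As in Proposition \ref{prop:positive}, at most $K'(T/R+1)$ of the events $\mathcal D_n$ occur. The claim follows.

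\emph{Step 3.} Given $\eps>0$, choose $s$ by Step 1. Then choose $K$ and $M$ by the regularity of $X$ and $Y$ and the tightness of the deficit. This fixes $M'$ and $J$. Finally choose $K'$ by Lemma \ref{lem:regular}-(c), applied at time $t+m+K$. The bounds at time $t+m+K'$ do not depend on $K'$. So, outside an event of asymptotic probability at most $\eps$, the failure of $X$ and $Y$ to meet in $[t+m-R,t+m]$ implies $\mathcal C_{t+m}$. This proves the first half of \eqref{meet}. For the second half, reverse time in Steps 2 and 3.
\end{proof}

\section{Inserting a layer}\label{sec:insertion}

Let $\eta$ be an independent copy of a layer. Define a new medium by
\[
\omega'_n:=\omega_n\quad(n\le t),\qquad\omega'_{t+1}:=\eta,\qquad\omega'_{n+1}(x+1):=\omega_n(x)\quad(n>t).
\]
For each value of $t$, it has law $\P$. Primes will refer to this medium and to paths of length $T+1$. In particular $X'$ is a sample from $Q'$, conditionally independent of $X$, and the results of Section \ref{sec:straight} apply to it. Set
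\begin{align*}
\Delta_t&:=F'-F,\\
\Delta_t^R&:=\theta+G'(t-R,X_{t-R};t+R+1,X_{t+R}+1)-G(t-R,X_{t-R};t+R,X_{t+R}).
\end{align*}
The second quantity is defined for $R\le t\le T-R$, and we set it equal to $0$ otherwise. For every fixed $t$,
\begin{equation}\label{mean}
\E\Delta_t=a_{T+1}-a_T.
\end{equation}

Inserting a step $1$ into a path $\pi$ right after time $t$ adds $\theta+\eta(\pi_t+1)$ to its energy. Since $\eta$ is independent of $\omega$, Jensen's inequality shows that the negative parts of $\Delta_t$ and $\Delta_t^R$ are bounded in $L^2(\bP)$, uniformly in $T$ and $R$.

For the reverse operation, let $r$ be the number of consecutive steps $0$ that $X'$ makes right after time $t$. Let $Y$ be the path of length $T$ obtained by deleting the step $1$ that follows them. If there is no such step, we delete the last step of $X'$ instead. The pair $(Y,r)$ determines $X'$. With $x:=X'_t$, the definition of $\omega'$ gives
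\begin{equation}\label{W}
|\En'(X')-\En(Y)|\le W:=|\theta|+|\eta(X'_{t+1})|+\Big|\sum_{i=2}^r\big(\omega'_{t+i}(x)-\omega'_{t+i}(x+1)\big)\Big|.
\end{equation}

\begin{lemma}\label{lem:UI}
The variables $W$ and $\Delta_t$ are bounded in $L^{11/10}(\bP)$, uniformly in $T$.
\end{lemma}

\begin{proof}
Let $\zeta_m$ be the last term in \eqref{W} with $m$ in place of $r$, divided by $m^{2/3}$. At a fixed site, all its $L^q$ norms are $O(m^{-1/6})$. By Lemma \ref{lem:animal}, $\bE\zeta_m^q\le C_qm^{1-q/6}$. Hence $\Xi:=\sup_m\zeta_m$ has bounded moments of all orders, and so does $\eta(X'_{t+1})$. By \eqref{runs}, $r^{2/3}$ has bounded moments of all orders below $9/8$. Since $W\le|\theta|+|\eta(X'_{t+1})|+r^{2/3}\Xi$, H\"older's inequality gives the bound on $W$.

If $\beta=\infty$, then $\Delta_t\le W$. If $\beta<\infty$, we use $\sum_{r\ge0}\frac12(1+r)^{-2}\le1$ and the injectivity of $X'\mapsto(Y,r)$ to get
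\[
e^{-\beta\Delta_t}\ge\av{\tfrac12(1+r)^{-2}e^{-\beta W}}'.
\]
By Jensen's inequality, $\Delta_t\le\av{W+C\log(2+r)}'$. The bound on $\Delta_t$ follows.
\end{proof}

\begin{prop}\label{prop:local}
$\displaystyle\lim_{R\to\infty}\limsup_{T\to\infty}\bE\,(\Delta_t-\Delta_t^R)^+=0$.
\end{prop}

\begin{proof}
By uniform integrability, it suffices to prove that $\{\Delta_t^R<\Delta_t-\eps\}$ is negligible for each $\eps>0$.

We first check that $X$ and $Y$ satisfy \eqref{meet}. Let $\beta<\infty$. On the event $\{r\le M,\ W\le M,\ \Delta_t\ge-M\}$ we have $Q'(X')\le e^{2\beta M}Q(Y)$, and each $Y$ comes from at most $M+1$ paths $X'$. The complement of this event has small probability for $M$ large. So \eqref{meet} follows from Proposition \ref{prop:positive}.

Let $\beta=\infty$. The deficit of $Y$ is at most $W-\Delta_t$, which is tight. The path $Y$ is obtained from $X'$ by deleting one step and changing at most $r+1$ of the visited sites, and $r$ is tight. The weights of $\omega$ near $Y$ are weights of $\omega'$ near $X'$. Hence $Y$ inherits the conclusion of Lemma \ref{lem:regular} from $X'$, and Proposition \ref{prop:zero} applies.

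Let $\mathcal M$ be the event that $X_n=X'_n$ for some $n\in[t-R,t]$, and $X_n=X'_{n+1}-1$ for some $n\in(t,t+R]$. We have $Y_n=X'_n$ for $n\le t$, and $Y_n=X'_{n+1}-1$ for $n\ge t+r$, as soon as a step $1$ was deleted. Since $r$ is tight, \eqref{meet} shows that the complement of $\mathcal M$ is negligible.

On $\mathcal M$, exchange the portions of $X$ and $X'$ before their last meeting in $[t-R,t]$. Exchange also their portions after their first meeting in $(t,t+R]$, translating them by $\pm(1,1)$. This is an involution of $\mathcal M$ that preserves $\En(X)+\En'(X')$, and it exchanges
\[
\xi:=(X_{t-R},X_{t+R})\qquad\hbox{and}\qquad\xi':=(X'_{t-R},X'_{t+R+1}-1).
\]
If $\beta=\infty$, both new paths must be maximizers, and therefore $\Delta^R_t=\Delta_t$ on $\mathcal M$.

If $\beta<\infty$, let $\mu$ and $\mu'$ be the laws of $\xi$ and $\xi'$, given $t$ and the media. The involution shows that their total variation distance is at most $Q\otimes Q'(\mathcal M^c)$. Outside the window the two media agree up to translation, so $\mu'(\xi)=e^{\beta(\Delta_t^R-\Delta_t)}\mu(\xi)$. Consequently
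\begin{equation}\label{TV}
Q(\Delta_t^R<\Delta_t-\eps)\le\frac{Q\otimes Q'(\mathcal M^c)}{1-e^{-\beta\eps}},
\end{equation}
and the proof is complete.
\end{proof}

We now perform many insertions at once.

\begin{prop}\label{prop:many}
For every fixed $R\ge1$, $\ \displaystyle\limsup_{T\to\infty}\bE\Delta_t^R\le\lambda-\delta(1-v)$.
\end{prop}

\begin{proof}
Let $t_1<\dots<t_k$ be the elements of $[R,T-R]$ in a given residue class modulo $2R$. Insert an independent layer after each $t_j$, every time shifting all later layers by one site. The resulting medium has law $\P$. Let $\tilde F$ be its point-to-line free energy with $T+k$ steps and slope $\theta+\delta$.

The windows $[t_j-R,t_j+R]$ have disjoint interiors. In the $j$-th window, the new medium is a translate of the one obtained by a single insertion at $t_j$. Restrict $\tilde F$ to the paths that agree with an old path outside the windows, up to the accumulated shifts. For $\beta<\infty$ this gives
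\[
e^{\beta\tilde F}\ge e^{\beta F}\Big\langle\exp\beta\Big(\sum_j\Delta^R_{t_j}+\delta(X_T+k)\Big)\Big\rangle .
\]
By Jensen's inequality, or directly if $\beta=\infty$,
\begin{equation}\label{add}
\tilde F\ge F+\Big\langle\sum_j\Delta_{t_j}^R+\delta(X_T+k)\Big\rangle .
\end{equation}
By Lemma \ref{lem:conc} and \eqref{flat}, $\E\tilde F\le(T+k)(\lambda+\delta v)$ and $\E F=T\lambda+o(T)$. By Lemma \ref{lem:tube}, $\bE X_T=vT+o(T)$. Hence
\[
\sum_j\bE\Delta^R_{t_j}\le k\big(\lambda-\delta(1-v)\big)+o(T).
\]
Sum over the $2R$ residue classes and divide by $T$.
\end{proof}

\section{The lattice results}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:lattice}]
Assume \eqref{flat}. By \eqref{mean} and Propositions \ref{prop:local} and \ref{prop:many},
\[
\limsup_{T\to\infty}\,(a_{T+1}-a_T)\le\lambda-\delta(1-v)<\lambda.
\]
This contradicts $a_T/T\to\lambda$. So $g$ has no corner in $(0,1)$ if $\beta<\infty$, and no corner at which $g(v)<\esssup\omega_\circ$ if $\beta=\infty$.

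Let $\beta=\infty$, and suppose that $b:=\esssup\omega_\circ$ is finite and is not an atom. By Lemma \ref{lem:animal}, for small $\eps$ the mean proportion of sites of a maximizer with weight above $b-\eps$ is at most $1/2$. Hence $g\le b-\eps/2$ everywhere.

A differentiable concave function is $C^1$. By \eqref{duality}, strict convexity of $\HV$ follows once we know that $g'(0+)=+\infty$ and $g'(1-)=-\infty$. For $\beta<\infty$ this is a consequence of Jensen's inequality, which gives
\[
g(v)\ge\E\omega_\circ-\beta^{-1}\big(v\log v+(1-v)\log(1-v)\big).
\]
For $\beta=\infty$ it follows from Martin's asymptotics $g(v)-g(0)\sim2\sqrt{v\operatorname{Var}\omega_\circ}$ as $v\to0$, see \cite{M04}, and from the symmetry $g(v)=g(1-v)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:correctors}]
We use the following theorem. It is proved in \cite{JR} for $\beta<\infty$, and in \cite{GRS} for $\beta=\infty$ and weights bounded below, for i.i.d.\ weights with more than two moments. Suppose that $g$ is differentiable at $v\in(0,1)$ and at the endpoints of the maximal interval containing $v$ on which $g$ is affine. Then the limit $U^v$ exists almost surely, its increments are stationary and integrable, and
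\[
\E\,U^v(n,x)=-g'(v)x-n\big(g(v)-vg'(v)\big).
\]
The endpoints in question lie in $(0,1)$, because $g'$ is infinite at $0$ and $1$. So the hypothesis holds for every $v$, by Theorem \ref{thm:lattice}. The function $G(\cdot,\cdot\,;T,y)$ satisfies the recursion \eqref{dHJ}, and hence so does $U^v$. Finally, $g'$ maps $(0,1)$ onto $\R$. Given $\theta$, choose $v$ with $g'(v)=-\theta$. Then $g(v)-vg'(v)=\HV(\theta)$ by \eqref{duality}.
\end{proof}

\section{The viscous equation in the continuum}\label{sec:continuum}

In the continuum a path can always absorb a shift by one, so no layer has to be inserted.

\begin{proof}[Proof of Theorem \ref{thm:pde}]
Let $|\omega_\circ|\le b$. For integers $m\le n$ and $x\in\R$, set
\[
F^\theta_{m,n}(x):=\log\mathsf W_{m,x}\Big[\exp\Big(\int_m^nV(t,X_t)\,dt+\theta(X_n-x)\Big)\Big],
\]
where $X$ starts from $x$ at time $m$. Denote by $Q$ and $\av\cdot$ the associated Gibbs measure and average. Set $\eta_\ell:=\sqrt{\ell\log\ell}$ and $a_n:=\E F^\theta_{0,n}(0)$.

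\emph{Step 1: a priori bounds.} Let $n-m\le\ell$, with $\ell\ge2$. The density of $Q$ with respect to Brownian motion with drift $\theta$ is at most $e^{2b(n-m)}$. Let $O_i$ be the oscillation of $X$ on $[i,i+1]$. Gaussian tail bounds and the entropy inequality give, for any fixed $c>0$ and all large $A$,
\begin{equation}\label{osc}
\av{e^{c\max_iO_i}}\le e^{C\sqrt\ell},\qquad\sum_i\av{O_i^2}\le C\ell,\qquad Q(|X_n-x|>A\ell)\le e^{-A\ell}.
\end{equation}
A Cameron-Martin shift on the first unit of time and Jensen's inequality then show that $|F^\theta_{m,n}(x)-F^\theta_{m,n}(y)|\le C\sqrt\ell$ for $|x-y|\le1$.

Changing one layer changes $F^\theta_{m,n}$ by at most $2b$. By Azuma's inequality, it is sub-Gaussian with variance of order $\ell$, and the same holds for the variables $\zeta_i(j)$ below. Hence the maximum of $|F^\theta_{m,n}(y)-a_{n-m}|$ over $0\le m\le n\le\ell$ and $|y|\le A\ell$ has mean at most $C\eta_\ell$.

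We have $F^\theta_{0,n}(0)=F^\theta_{0,m}(0)+\log\av{\exp F^\theta_{m,n}(X_m)}$, where the average refers to $[0,m]$. By the last bound in \eqref{osc}, it follows that $|a_n-a_m-a_{n-m}|\le C\eta_n$. So the limit \eqref{contH} exists, and $|a_n-n\HV(\theta)|\le C\eta_n$.

From now on, suppose that $\HV$ is affine on $[\theta-\delta,\theta+\delta]$, with slope $v$ and $\HV(\theta)=\lambda$. Let $T$ be a power of $2$ and $F:=F^\theta_{0,T}(0)$.

\emph{Step 2: straightness.} Let $\ell\le T$ be a power of $2$. For $0\le i<T/\ell$, set
\[
j_i:=\lfloor X_{i\ell}\rfloor,\qquad D_i:=\sup_{0\le t\le\ell}|X_{i\ell+t}-X_{i\ell}-vt|.
\]
We claim that
\begin{equation}\label{contstraight}
\bE\sum_iD_i\le C(T/\ell)\,\eta_\ell .
\end{equation}
Define
\[
\zeta_i(j):=\sup_{x\in[j,j+1)}\Big(F^\theta_{i\ell,(i+1)\ell}(x)+\log\av{e^{\delta D_i/2}}\Big)-\ell\lambda,
\]
where the average refers to the $i$-th block with starting point $x$. We have $D_0\le\max_iO_i+|v|+\max_{m\le\ell}|X_m-x-vm|$, with $m$ integer. The Cauchy-Schwarz inequality and \eqref{osc} give
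\[
\log\av{e^{\delta D_0/2}}\le C\sqrt\ell+\tfrac12\log\sum_{m\le\ell,\,\pm}\av{e^{\pm\delta(X_m-x-vm)}}.
\]
The logarithm of each term in this sum equals
\[
F_{0,m}^{\theta\pm\delta}(x)\mp\delta vm+\log\av{\exp F^\theta_{m,\ell}(X_m)}^\pm-F^\theta_{0,\ell}(x),
\]
where $\av\cdot^\pm$ refers to $[0,m]$ and the slope $\theta\pm\delta$. Since $\HV(\theta\pm\delta)\mp\delta v=\lambda$, Step 1 yields $\E\zeta_i(j)\le C\eta_\ell$.

By the Markov property, $\av{\exp\sum_i(\frac\delta2D_i-\zeta_i(j_i))}\le e^{T\lambda-F}$. Hence
\[
\tfrac\delta2\,\bE\sum_iD_i\le C\eta_T+C(T/\ell)\eta_\ell+\bE\sum_i\big(\zeta_i(j_i)-\E\zeta_0(0)\big).
\]
For a fixed sequence $(j_i)$, the last sum is sub-Gaussian with variance of order $T$. Give this sequence the weight $\prod_i\frac13(1+|j_{i+1}-j_i|)^{-2}$. These weights add up to at most $1$, and by \eqref{osc} the mean of minus their logarithm is at most $C(T/\ell)\log\ell$. Lemma \ref{lem:entropy} now proves \eqref{contstraight}. Taking $\ell=T$, we also get $\bE X_T=vT+o(T)$.

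\emph{Step 3: two independent samples $X,Y$ from $Q$ satisfy \eqref{meet}.} Let $\ell$ be large and $s:=\ell^{2/3}$. For a cell $z=(n-1,n]\times[j,j+1)$ in the $i$-th block, let $\tau_z$ be the time that $X$ spends in $z$, and set
\[
\psi_z:=\one\{D_i\le s,\ 2s\le|j-j_i-v(n-i\ell)|\le10s\}.
\]
Then $\psi_z\tau_z=0$. Raising the weight of $z$ by $h>0$ therefore divides $\av{\psi_z}$ by $\av{e^{h\tau_z}}\ge1+h\av{\tau_z}$. The weights are bounded, so $\E[\av{\psi_z}\av{\tau_z}]\le CI_s(z)$, with $I_s$ defined as in Section \ref{sec:meeting}.

The proof of Lemma \ref{lem:influence} applies, with the skeleton $(j_i,\one\{D_i\le s\})_i$. It gives $\sum_zI_s(z)\le CT\sqrt{s\log\ell/\ell}$. Together with \eqref{contstraight}, we obtain
\[
\frac1T\int_0^T\bP\big(4s<|X_t-Y_t|\le8s\big)\,dt\le C\ell^{-1/6}\sqrt{\log\ell}.
\]
This is summable over dyadic $\ell\le T$. Larger distances are excluded by \eqref{contstraight} with $\ell=T$. In view of \eqref{osc}, $|X_t-Y_t|$ is thus tight for $t$ uniform in $\{0,\dots,T-1\}$.

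Given their values outside $(n,n+1)$, the paths $X,Y$ are independent Brownian bridges, up to a density bounded above and below. If their distance at times $n$ and $n+1$ is at most $s$, they meet in between with conditional probability at least $c(s)>0$. The counting argument in Step 2 of Proposition \ref{prop:positive} now gives \eqref{meet}.

\emph{Step 4: one shift.} Set $\omega'_n:=\omega_n$ for $n\le t$ and $\omega'_n(x+1):=\omega_n(x)$ for $n>t$. Then $\Delta_t:=F'-F$ has mean $0$. Let $h$ be the function that is $0$ before $t$, $1$ after $t+1$ and affine in between. Let $X'$ be a sample from $Q'$, and set $Y:=X'-h$. By the Cameron-Martin formula, the law of $Y$ has density $e^{\varphi-\Delta_t}$ with respect to $Q$. Here $\varphi$ depends only on the path on $[t,t+1]$, and $|\varphi(X)|\le C+|X_{t+1}-X_t|$. Define
\[
\Delta_t^R:=\log\av{e^\varphi\mid X_{t-R},X_{t+R}}\qquad\hbox{for $R\le t\le T-R$,}
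\]
and $\Delta_t^R:=0$ otherwise. By Jensen's inequality,
\[
\av\varphi\le\Delta_t\le\av{\varphi(Y)}',\qquad\Delta_t^R\ge\av{\varphi\mid X_{t-R},X_{t+R}}.
\]
By \eqref{osc}, the variables $\varphi(Y)$, $\Delta_t$ and $(\Delta^R_t)^-$ are bounded in $L^2(\bP)$. In particular the density $e^{\varphi(Y)-\Delta_t}$ is tight, so \eqref{meet} holds for $X$ and this $Y$.

Given their portions on $[t,t+1]$, the paths $X$ and $Y$ are Markov processes with the same transition laws, both backward from $t$ and forward from $t+1$. Let $\mathcal M$ be the event that they meet in $[t-R,t]$ and in $[t+1,t+R]$. By the coupling inequality, the laws of $(X_{t-R},X_{t+R})$ and $(Y_{t-R},Y_{t+R})$ are at total variation distance at most $Q\otimes Q'(\mathcal M^c)$. The density of the second with respect to the first is $e^{\Delta_t^R-\Delta_t}$. So \eqref{TV} holds with $\beta=1$, and we conclude as in Proposition \ref{prop:local} that
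\begin{equation}\label{contlocal}
\liminf_{R\to\infty}\ \liminf_{T\to\infty}\ \bE\Delta_t^R\ge0.
\end{equation}

\emph{Step 5: many shifts.} Perform the shift at the times $t_1<\dots<t_k$ of a residue class modulo $2R$ in $[R,T-R]$. Let $\tilde F$ be the free energy on $[0,T]$ of the resulting medium, with slope $\theta+\delta$. By the Cameron-Martin formula, $e^{\tilde F-F}=\av{\exp(\sum_j\varphi_j+\delta(X_T+k))}$. Conditioning on the path outside the windows and using Jensen's inequality, we get \eqref{add}.

Now $\E\tilde F=T(\lambda+\delta v)+o(T)$, $\E F=T\lambda+o(T)$ and $\bE X_T=vT+o(T)$. Therefore $\sum_j\bE\Delta^R_{t_j}\le-\delta k+o(T)$. Summing over the residue classes gives $\limsup_T\bE\Delta_t^R\le-\delta$ for every $R$, which contradicts \eqref{contlocal}.
\end{proof}

\appendix

\section{Auxiliary estimates}

The results of this appendix use only (A1)-(A2), and not \eqref{flat}. Norms refer to $\P$.

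\begin{lemma}\label{lem:conc}
For every $\theta$ and $q$,
\[
\big\|\X_\ell\one_{\{\X_\ell>\ell^{5/9}\}}\big\|_4\le C_q\ell^{-q}
\qquad\hbox{and}\qquad
n\HV(\theta)-Cn^{5/9}\le\E F_n^\theta\le n\HV(\theta).
\]
\end{lemma}

\begin{proof}
Consider one of the free energies in the definition of $\X_\ell$. Resampling a layer changes it by at most the largest change among $\ell+1$ weights, which has $L^q$ norm at most $C_q\ell^{1/q}$. By Burkholder's inequality, its deviation from the mean has $L^q$ norm at most $C_q\ell^{1/2+1/q}$ for $q\ge2$. There are $O(\ell^2)$ such free energies, so $\|\X_\ell\|_q\le C_q\ell^{1/2+3/q}$. Since $q$ is arbitrary, the first estimate follows.

Let $F^{(x)}_m$ be the point-to-line free energy with $m$ steps from $(n,x)$, the slope being applied to the displacement. It is independent of the first $n$ layers and has the law of $F^\theta_m$. With $\av\cdot$ referring to the first $n$ steps,
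\[
F_n^\theta+\av{F_m^{(X_n)}}\le F^\theta_{n+m}\le F_n^\theta+\max_{0\le x\le n}F_m^{(x)}.
\]
The left inequality shows that $\E F^\theta_n$ is superadditive, which gives the upper bound. The right inequality gives $\E F^\theta_{2n}\le2\E F^\theta_n+Cn^{5/9}$. Iterating it, we get the lower bound.
\end{proof}

\begin{lemma}\label{lem:animal}
Let $\zeta(n,x)$ be a fixed nonnegative function of the medium translated by $(n,x)$. Assume that it depends only on the layers at distance at most $m$ from $n$, where $m\ge1$. Then
\[
\E\max_{\pi_0=0}\sum_{n=0}^T\zeta(n,\pi_n)\le CmT\,\|\zeta(0,0)\|_4 .
\]
\end{lemma}

\begin{proof}
Fix $a>0$ and a residue class of times modulo $2m+1$. Let $N$ be the largest number of sites on one path, with times in this class, at which $\zeta>a$. Put $\rho:=\P(\zeta(0,0)>a)$. There are at most $\binom{T+1}k\binom{T+k}k\le(CT/k)^{2k}$ ways to choose $k$ sites on a path, and the values of $\zeta$ at different times of the class are independent. Hence $\P(N\ge k)\le(CT\sqrt\rho/k)^{2k}$, and so $\E N\le CT\sqrt\rho$. Sum over the classes and integrate in $a$, using $\int_0^\infty\P(\zeta>a)^{1/2}da\le2\|\zeta\|_4$.
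\end{proof}

\begin{lemma}\label{lem:entropy}
Let $(S_\Sigma)$ be a countable family of random variables such that $\E e^{\mu S_\Sigma}\le e^{\mu^2\sigma^2}$ for all $\mu>0$. Let $\kappa(\Sigma)>0$ satisfy $\sum_\Sigma\kappa(\Sigma)\le1$. Then every random index $\Sigma$ satisfies
\[
\bE S_\Sigma\le2\sigma\big(\bE\log(1/\kappa(\Sigma))\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
By Jensen's inequality, $\bE[\mu S_\Sigma+\log\kappa(\Sigma)]\le\log\sum_{\Sigma'}\kappa(\Sigma')\E e^{\mu S_{\Sigma'}}\le\mu^2\sigma^2$. Optimize in $\mu$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ASS} M.~Aizenman, R.~Sims and S.~L.~Starr, \emph{Extended variational principle for the Sherrington-Kirkpatrick spin-glass model}, Phys. Rev. B 68 (2003).

\bibitem{Al} K.~S.~Alexander, \emph{Approximation of subadditive functions and convergence rates in limiting-shape results}, Ann. Probab. 25 (1997).

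\bibitem{AD} A.~Auffinger and M.~Damron, \emph{Differentiability at the edge of the percolation cone and related results in first-passage percolation}, Probab. Theory Related Fields 156 (2013).

\bibitem{BCK} Y.~Bakhtin, E.~Cator and K.~Khanin, \emph{Space-time stationary solutions for the Burgers equation}, J. Amer. Math. Soc. 27 (2014).

\bibitem{BD1} Y.~Bakhtin and D.~Dow, \emph{Differentiability of the shape function for directed polymers in continuous space}, preprint (2023).

\bibitem{BD2} Y.~Bakhtin and D.~Dow, \emph{Differentiability of the effective Lagrangian for Hamilton-Jacobi-Bellman equations in dynamic random environments}, arXiv:2305.17276.

\bibitem{BE} Y.~Bakhtin and B.~Edidin, \emph{Differentiability of shape function for piecewise smooth Lagrangians in Poissonian random environments}, arXiv:2610.29966.

\bibitem{BK} Y.~Bakhtin and K.~Khanin, \emph{On global solutions of the random Hamilton-Jacobi equations and the KPZ problem}, Nonlinearity 31 (2018).

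\bibitem{BL} Y.~Bakhtin and L.~Li, \emph{Thermodynamic limit for directed polymers and stationary solutions of the Burgers equation}, Comm. Pure Appl. Math. 72 (2019).

\bibitem{CS} P.~Cardaliaguet and P.~E.~Souganidis, \emph{On the existence of correctors for the stochastic homogenization of viscous Hamilton-Jacobi equations}, C. R. Math. Acad. Sci. Paris 355 (2017).

\bibitem{CH} P.~Carmona and Y.~Hu, \emph{On the partition function of a directed polymer in a Gaussian random environment}, Probab. Theory Related Fields 124 (2002).

\bibitem{D} A.~Davini, \emph{Stochastic homogenization of nondegenerate viscous HJ equations in 1d}, arXiv:2306.12145.

\bibitem{DDGLR} T.~D.~Drivas, A.~Dunlap, C.~Graham, J.~La and L.~Ryzhik, \emph{Invariant measures for stochastic conservation laws on the line}, arXiv:2201.12641.

\bibitem{GRS} N.~Georgiou, F.~Rassoul-Agha and T.~Sepp\"al\"ainen, \emph{Stationary cocycles and Busemann functions for the corner growth model}, Probab. Theory Related Fields 169 (2017).

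\bibitem{HM} O.~H\"aggstr\"om and R.~Meester, \emph{Asymptotic shapes for stationary first passage percolation}, Ann. Probab. 23 (1995).

\bibitem{JR} C.~Janjigian and F.~Rassoul-Agha, \emph{Busemann functions and Gibbs measures in directed polymer models on $\Z^2$}, Ann. Probab. 48 (2020).

\bibitem{JST} W.~Jing, P.~E.~Souganidis and H.~V.~Tran, \emph{Stochastic homogenization of viscous superquadratic Hamilton-Jacobi equations in dynamic random environment}, Res. Math. Sci. 4 (2017).

\bibitem{KV} E.~Kosygina and S.~R.~S.~Varadhan, \emph{Homogenization of Hamilton-Jacobi-Bellman equations with respect to time-space shifts in a stationary ergodic medium}, Comm. Pure Appl. Math. 61 (2008).

\bibitem{KY} E.~Kosygina and A.~Yilmaz, \emph{Homogenization of nonconvex viscous Hamilton-Jacobi equations in stationary ergodic media in one dimension}, arXiv:2403.15963.

\bibitem{LN} C.~Licea and C.~M.~Newman, \emph{Geodesics in two-dimensional first-passage percolation}, Ann. Probab. 24 (1996).

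\bibitem{LS} P.-L.~Lions and P.~E.~Souganidis, \emph{Correctors for the homogenization of Hamilton-Jacobi equations in the stationary ergodic setting}, Comm. Pure Appl. Math. 56 (2003).

\bibitem{MP} J.~Mairesse and B.~Prabhakar, \emph{The existence of fixed points for the $\cdot/GI/1$ queue}, Ann. Probab. 31 (2003).

\bibitem{M02} J.~B.~Martin, \emph{Linear growth for greedy lattice animals}, Stochastic Process. Appl. 98 (2002).

\bibitem{M04} J.~B.~Martin, \emph{Limiting shape for directed percolation models}, Ann. Probab. 32 (2004).

\bibitem{NP} C.~M.~Newman and M.~S.~T.~Piza, \emph{Divergence of shape fluctuations in two dimensions}, Ann. Probab. 23 (1995).

\bibitem{RS} F.~Rassoul-Agha and T.~Sepp\"al\"ainen, \emph{Quenched point-to-point free energy for random walks in random potentials}, Probab. Theory Related Fields 158 (2014).

\bibitem{Ro} H.~Rost, \emph{Non-equilibrium behaviour of a many particle process: density profile and local equilibria}, Z. Wahrsch. Verw. Gebiete 58 (1981).

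\bibitem{Se} T.~Sepp\"al\"ainen, \emph{Scaling for a one-dimensional directed polymer with boundary conditions}, Ann. Probab. 40 (2012).

\bibitem{WA} J.~Wehr and M.~Aizenman, \emph{Fluctuations of extensive functions of quenched random couplings}, J. Statist. Phys. 60 (1990).

\end{thebibliography}
\end{document}
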